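# The hard Lefschetz theorem and the Hodge–Riemann relations for Hamiltonian GKM manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Hamiltonian GKM manifold satisfies the hard Lefschetz theorem and the Hodge–Riemann relations. This holds for the symplectic class, and more generally for every class that is positive on the invariant two-spheres. No Kähler structure is assumed. The result answers questions of Karshon and Tolman for GKM manifolds in all dimensions, and it implies that their Duistermaat–Heckman measures are log-concave. We also answer Karshon's question for all circle actions in dimension six, and for circle actions with index-increasing moment map in every dimension.

## 1. Introduction

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n>0$, with a Hamiltonian action of a torus $T$ whose fixed points are isolated. Cohomology has real coefficients, and it vanishes in odd degrees. The action is *GKM* if the weights at each fixed point are pairwise linearly independent. There are then $n$ invariant symplectic two-spheres through each fixed point. These are the edges of the GKM graph.

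Goldin–Tolman [GT] and Sabatini–Tolman [ST] extended parts of Schubert calculus to this setting. Behind that work lies the question of how much these manifolds resemble projective varieties. Even in the GKM case they need not have an invariant Kähler structure [T, GKZ], so classical Hodge theory is not available. Karshon asked whether they nevertheless satisfy the hard Lefschetz theorem, and Tolman asked whether their even Betti numbers are at least unimodal [BIRS, Problems 4.2 and 4.3].

**Previous results.** Hard Lefschetz was known for Kähler actions, for semifree actions (see [BIRS]), and for self-indexing moment maps [CK2]. For GKM manifolds, Cho and Kim proved it in dimension six, assuming that the GKM graph is index increasing [CK3].

Unimodality was known in dimension eight [CK1], in dimension ten [C2], and for index-increasing moment maps [C1]. Luo [Lu] had earlier treated GKM manifolds of dimensions eight and ten whose moment map is in general position. From dimension twelve on, only partial inequalities were known; see [C2].

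**New results.** Say that $L\in H^2(M)$ *satisfies HL and HR* if, for $0\le 2i\le n$:

* **(HL)** the map $L^{n-2i}:H^{2i}(M)\to H^{2n-2i}(M)$ is an isomorphism;
* **(HR)** $(-1)^i\int_M a^2L^{n-2i}>0$ for every nonzero $a\in H^{2i}(M)$ with $L^{n-2i+1}a=0$.

**Theorem A.** *Let $M$ be a Hamiltonian GKM manifold. Every class $L\in H^2(M)$ with positive integral over each edge of the GKM graph satisfies HL and HR. In particular, $[\omega]$ does.*

**Corollary B.** *Let $M$ be a Hamiltonian GKM manifold.*

1. *Its even Betti numbers are unimodal: $b_0\le b_2\le\dots\le b_{2\lfloor n/2\rfloor}$.*
2. *Its Duistermaat–Heckman measure is log-concave.*
3. *Suppose that canonical classes exist, in the sense of [GT, ST]. Then for $2i\le n$ the canonical graph contains $b_{2i}$ vertex-disjoint paths from the fixed points of index $2i$ to those of index $2n-2i$.*

Log-concavity was known for Kähler actions [G], in complexity one [CK4], and for certain actions of complexity two [Li]. It fails for general Hamiltonian actions [Ka].

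**Theorem C.** *Let $T=S^1$, with moment map $\mu$. Then $[\omega]$ satisfies HL and HR in each of the following cases:*

1. *$\dim M=6$;*
2. *$\mu(p)<\mu(q)$ whenever the fixed point $p$ has smaller index than the fixed point $q$.*

We do not settle Karshon's question for arbitrary circle actions in dimension at least eight.

**Method.** We sweep a hyperplane across the GKM graph, in the spirit of McMullen's proof for simple polytopes [M] and of the cross-sections of Guillemin and Zara [GZ]. McMullen's argument restricts classes to invariant divisors, and a GKM manifold may have none. We use two other tools.

First, we replace the Lefschetz forms by the exponential sums that compute $\int_M ab\,e^{L}$ equivariantly. Their Gram determinants are log-concave, which prevents them from degenerating during the sweep. Second, a version of the sweep with two equivariant parameters gives a Harnack-type inequality. This inequality keeps the forms definite as the equivariant parameter tends to zero.

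## 2. Polarizations

A *filtered space* is a finite-dimensional real vector space $V$ with subspaces $0=F_{-1}\subset F_0\subset F_1\subset\cdots$ whose union is $V$. A symmetric bilinear form $h$ on $V$ is a *polarization* if, for every $i$, the form $h|_{F_i}$ is nondegenerate and $(-1)^ih$ is positive definite on
$$V_i=F_i\cap F_{i-1}^\perp .$$

Let $\tau_i(h)$ be the determinant of $h|_{F_i}$ in a fixed basis. Being a polarization is an open condition, and it depends only on the signatures of the forms $h|_{F_i}$. Hence:

**(P)** In a connected continuous family of forms on which no $\tau_i$ vanishes, if one form is a polarization then all are.

The next lemma is a real version of Griffiths' curvature computation for Hodge bundles.

**Lemma 2.1.** *Let $X$ be a finite set, let $\mathbb R^X$ be filtered, and let $E_x$, $x\in X$, be nonzero real numbers. Let $H_u\in\mathbb R^X$ depend linearly on $u$, with $H_uF_i\subset F_{i+1}$ for all $i$. For $u$ in an open convex set $U$, put*
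$$h_u(a,b)=\sum_{x\in X}\frac{a(x)b(x)e^{-H_u(x)}}{E_x}.$$
*Then each connected component $\Omega$ of $\{u\in U: h_u\text{ is a polarization}\}$ is convex, and each function $\log|\tau_i(h_u)|$ is concave on $\Omega$.*

*Proof.* Along a line through a point of $\Omega$, the forms are $h(e^{rN}a,b)$, where $h$ is a polarization, $N$ is self-adjoint, and $NF_j\subset F_{j+1}$. Let $\pi$ be the $h$-orthogonal projection onto $F_i$. The second derivative of $\log|\tau_i|$ at $r=0$ is
$$\operatorname{tr}\big(\pi N(1-\pi)N|_{F_i}\big)=\sum_v\frac{h\big((1-\pi)Nv,(1-\pi)Nv\big)}{h(v,v)},$$
where $v$ runs over orthogonal bases of $V_0,\dots,V_i$. Only vectors $v\in V_i$ contribute, and for these $(1-\pi)Nv\in V_{i+1}$. So every term is at most zero.

It follows that on any segment contained in $\Omega$, the function $|\tau_i|$ is at least the smaller of its two endpoint values. This bound passes to limits. By (P), the set of pairs $(u,u')$ with $[u,u']\subset\Omega$ is therefore closed in $\Omega\times\Omega$. It is also open and nonempty, so $\Omega$ is convex. ∎

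**Lemma 2.2.** *Filter $H^*(M)$ by $F_i=H^{\le 2i}(M)$. If $\int_M ab\,e^L$ is a polarization, then $L$ satisfies HL and HR.*

*Proof.* If $a\in H^{2i}(M)$ and $L^{n-2i+1}a=0$, then $a\in F_i\cap F_{i-1}^\perp$. This gives HR. It follows that $L^{n-2i}$ is injective on $H^{2i}(M)$, and Poincaré duality gives HL. ∎

## 3. The local model at a vertex

Let $W$ be a set of $d+1\ge1$ nonconstant real affine functions $w(z)$ with distinct roots $z_w$. Let $W^+$ and $W^-$ consist of the functions of positive and negative slope. For $J\subset W$ put $\Pi_J=\prod_{w\in J}w$. Define
$$E_w=|w'|\prod_{v\ne w}v(z_w),\qquad \beta_w=\prod_{v(z_w)<0}v,\qquad \bar\beta_w=\prod_{v(z_w)>0}v,\qquad \lambda_w=\deg\beta_w .$$
Thus $E_w$ has sign $(-1)^{\lambda_w}$, and $\deg\bar\beta_w=d-\lambda_w$.

If $y\in\mathbb R$ is not a root, put $\theta_y=\prod_{v(y)<0}v$. Let $G_i\subset\mathbb R[z]$ be spanned by the polynomial multiples of the $\theta_y$ that have degree at most $i$. Each of $\beta_w$, $\Pi_W/\bar\beta_w$, $\Pi_{W^+}$ and $\Pi_{W^-}$ equals some $\theta_y$.

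Let $J=W^\pm$ and $K=W\setminus J$. Regard $\mathbb R^J$ as the space of functions on $\{z_w:w\in J\}$, and filter it by the restrictions $G_i^J$ of the $G_i$. Put
$$h^J_\sigma(f,g)=\sum_{w\in J}\frac{f(z_w)g(z_w)e^{\sigma z_w}}{E_w}.$$

The substitution $z\mapsto-z$ exchanges $W^+$ with $W^-$ and $\sigma$ with $-\sigma$. Positive rescalings of the functions $w$ multiply all the forms by one positive constant. **In the proofs of this section we therefore assume that $J=W^+$ and that all slopes are $\pm1$.**

With this convention $\beta_w(z_w)\neq0$, while $\beta_w(z_v)=0$ for $v\in J$ with $z_v>z_w$. So the $\beta_w$, $w\in J$, form a basis of $\mathbb R^J$. Similarly, so do the $\bar\beta_w$.

**Lemma 3.1.** *The $\beta_w$ with $w\in J$ and $\lambda_w\le i$ form a basis of $G_i^J$.*

*Proof.* Suppose that $f\theta_y$ and $g\Pi_W/\theta_{y'}$ have total degree at most $d-1$. Their pairing under $h_0^J$ is the sum of the residues of $fg\theta_y/\theta_{y'}$ at the roots of $J$.

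This rational function has degree at most $-2$. If $y'<y$, all its poles are roots of $J$. If $y'\ge y$, none are. In both cases the pairing is zero.

Hence $G_i^J$ is orthogonal to every $\bar\beta_w$ with $\lambda_w>i$. Since $h_0^J$ is nondegenerate, $\dim G_i^J\le\#\{w\in J:\lambda_w\le i\}$. ∎

Suppose now that $m=|J|\ge k=|K|$. Define $\iota:\mathbb R^K\to\mathbb R^J$ by interpolating with a polynomial of degree less than $k$. Let $C\subset\mathbb R^J$ have basis
$$c_j=z^{j-k}\Pi_K\qquad(k\le j<m),$$
and filter it by $C_i=\operatorname{span}(c_j:j\le i)$. Then $\mathbb R^J=\iota\mathbb R^K\oplus C$.

**Lemma 3.2.** *Let $J=W^\pm$ with $|J|\ge|K|$. Then $G_i^J=\iota G_i^K\oplus C_i$. After each $c_j$ is rescaled by $|\sigma|^{j-d/2}$, the matrix of $h^J_\sigma$ converges, as $\sigma\to0^\pm$, to the orthogonal sum of $h_0^K$ and a polarization of $C$.*

*Proof.* Division with remainder by $\Pi_J$ or $\Pi_K$ preserves $G_i$. So any $f\in G_i$ can be written as $u\Pi_J+v\Pi_K+r$, with all three terms in $G_i$, with $\deg(v\Pi_K)<m$, and with $\deg r<k$. This gives one inclusion. Conversely, $C_i\subset G_i^J$, and $\iota(f|_K)$ is the restriction of the remainder of $f$ modulo $\Pi_K$.

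Let $D(f)$ be the sum of the residues of $f/\Pi_W$ at all the roots. Then
$$h^J_\sigma(f,g)-h^K_\sigma(f,g)=D(fge^{\sigma z}),$$
and we have $D(z^r)=0$ for $r<d$ and $D(z^d)=(-1)^k$. Here $d=m+k-1$. Let $f,g$ have degree less than $k$. Expanding the exponential gives, as $\sigma\to0^+$,
$$h^J_\sigma(f,g)\to h^K_0(f,g),\qquad \sigma^{j-d/2}\,h^J_\sigma(f,c_j)=O\big(\sigma^{(m-k+1)/2}\big),$$
$$\sigma^{j+l-d}\,h^J_\sigma(c_j,c_l)\to\frac{(-1)^k}{(d-j-l)!},$$
where $1/r!=0$ for $r<0$.

Put $R=m-k-1$. For $0\le r\le R$, multiplying row $a$ by $(R-a)!$ reduces the following determinant to a Vandermonde determinant:
$$\det\left(\frac1{(R-a-b)!}\right)_{0\le a,b\le r}=\frac{\prod_{0\le a<a'\le r}(a-a')}{\prod_{a=0}^r(R-a)!}.$$
Its sign is $(-1)^{r(r+1)/2}$. So the limiting form on $C$ is a polarization. ∎

**Lemma 3.3.** *For $J=W^\pm$, the form $h^J_\sigma$ is a polarization whenever $\pm\sigma>0$. If $|J|\le|K|+1$, it is also a polarization at $\sigma=0$.*

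*Proof.* We use induction on $|W|$, and we may assume $J\ne\emptyset$. In the basis $e^{-\sigma z_w/2}\beta_w$, the form converges as $\sigma\to+\infty$ to a diagonal form with signs $(-1)^{\lambda_w}$. By Lemma 3.1 it is a polarization for large $\sigma$. By (P), it suffices to prove that it is nondegenerate on each $G_i^J$ in the stated range.

*Case 1: $K=\emptyset$ and $\sigma>0$.* Here $G_i$ consists of all polynomials of degree at most $i$, and we may assume $i<d$. The $h_0^J$-orthogonal complement of $G^J_i$ is $G^J_{d-1-i}$. So if $f\in G_i$ lies in the radical of $h_\sigma^J|_{G_i^J}$, then $fe^{\sigma z}-g$ vanishes at $d+1$ points for some polynomial $g$ of degree at most $d-1-i$. Differentiating $d-i$ times and applying Rolle's theorem shows that $f=0$.

*Case 2: $K\neq\emptyset$, and either $\sigma>0$, or $\sigma=0$ and $|J|\le|K|$.* For $v\in W$, use a subscript $v$ for the objects attached to $W\setminus\{v\}$. Then
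$$G_i\subset G_{i,v},\qquad vG_{i-1,v}\subset G_i,\qquad h_v(f,g)=h^J_\sigma(f,vg).$$
By induction, $h_v$ is a polarization.

Suppose $f\in G_i$ lies in the radical of $h^J_\sigma|_{G_i^J}$. Then $f$ is $h_v$-orthogonal to $G_{i-1,v}$. So $(-1)^ih_v(f,f)\ge0$, with equality only if $f$ vanishes at the roots of $J\setminus\{v\}$. Choose $u\in J$ and $v\in K$. The function $u+v$ is constant, so
$$h_u(f,f)+h_v(f,f)=(u+v)\,h^J_\sigma(f,f)=0 .$$
Hence $h_v(f,f)=0$, and $f|_J=0$.

*Case 3: $\sigma=0$ and $|J|=|K|+1$.* Either $K$ is empty, or Case 2 applies with the two sides exchanged. So $h^K_0$ is a polarization. Now apply Lemma 3.2. The space $C$ is spanned by $c_k$ and $d=2k$, so no rescaling occurs. ∎

## 4. Cross-sections of the GKM graph

In this section and the next, $M$ and $L$ are as in Theorem A. By adding a trivially acting circle if necessary, we assume $\dim T\ge2$.

### 4.1. Standard facts

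Put $S=\operatorname{Sym}(\mathfrak t^*)$ and $A=\bigoplus_i A^i$, where $A^i=H_T^{2i}(M)$. Write $a_p\in S$ for the restriction of $a\in A$ to a vertex $p$. Let $\alpha_{p,e}$ be the weight at $p$ along the edge $e$, and put $\varepsilon_p=\prod_e\alpha_{p,e}$. Call $\zeta\in\mathfrak t$ *regular* if no weight vanishes on it. We use the following facts [AB, Ki, GZ].

* **(F1)** $\int_Ma=\sum_pa_p/\varepsilon_p$.
* **(F2)** For an edge $e=pq$, we have $\alpha_{q,e}=-\alpha_{p,e}$. Modulo $\alpha_{p,e}$, we have $a_p\equiv a_q$, and the multisets of weights at $p$ and $q$ agree.
* **(F3)** $A$ is a free $S$-module, it embeds in $\bigoplus_pS$, and $A/\mathfrak t^*A=H^*(M)$. For regular $\zeta$, the Betti number $b_{2i}$ is the number of vertices at which exactly $i$ weights are negative on $\zeta$.

Lift $L$ to $\tilde L\in A^1$, and put $\psi_p=-\tilde L_p$. Localization on an edge $e=pq$ gives
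$$\psi_q-\psi_p=\Big(\int_eL\Big)\alpha_{p,e},$$
which is a positive multiple of $\alpha_{p,e}$.

The next lemma is a variant of the construction of Thom classes in [GZ].

**Lemma 4.1.** *Let $\zeta\in\mathfrak t$, and suppose that at most one weight at $p$ vanishes on $\zeta$. Put $Z=\{p\}$ if none does, and $Z=\{p,q\}$ if the weight of the edge $pq$ does. Then there is a homogeneous class $\gamma\in A$ with*
$$\gamma_p=\prod_{\alpha_{p,e}(\zeta)<0}\alpha_{p,e},\qquad \gamma_r=0\quad\text{for all }r\notin Z\text{ with }\psi_r(\zeta)\le\psi_p(\zeta).$$

*Proof.* Choose a regular $\zeta'$ close to $\zeta$, with $\alpha_{p,pq}(\zeta')>0$ in the second case. Orient the edges so that $\psi(\zeta')$ increases along them. Put
$$U=Z\cup\{r:\psi_r(\zeta)>\psi_p(\zeta)\}.$$
By (F2), $\psi(\zeta)$ is nonconstant on every edge meeting $Z$, other than $pq$. So no oriented edge leaves $U$, and no oriented edge goes from $U$ to $p$. We can therefore list the vertices as $p_1,p_2,\dots$, compatibly with the orientation, starting with the complement of $U$ followed by $p$.

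Let $A_{(j)}$ consist of the classes vanishing at $p_1,\dots,p_{j-1}$. By (F2) and the GKM condition, restriction to $p_j$ embeds $A_{(j)}/A_{(j+1)}$ in the ideal generated by the product of the weights at $p_j$ that are negative on $\zeta'$. By (F3), the Hilbert series of these ideals add up to the Hilbert series of $A$. So all these embeddings are surjective. Now take $p_j=p$. ∎

### 4.2. Cuts and their forms

Fix linearly independent $\xi,\eta\in\mathfrak t$ and a nonempty finite set $\Lambda\subset\mathbb R$. Only $\Lambda=\{0\}$ and $\Lambda=\{0,1\}$ will be needed. Put $\zeta(z)=\xi+z\eta$ and
$$W_p=\{\alpha_{p,e}(\zeta(z))\}_e\ \cup\ \{z-z_0\}_{z_0\in\Lambda}.$$
We assume that $(\xi,\eta,\Lambda)$ is *generic*: for each $p$, these $d+1=n+|\Lambda|$ functions are nonconstant and have distinct roots.

Every polynomial in $z$ of degree at most $i$ is the restriction to the line $\zeta(z)$ of a homogeneous element of $S$ of degree $i$. We use such lifts without comment.

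Attach to each vertex $p$ one *leg* for each $z_0\in\Lambda$. Its only endpoint is $p$. An *arc* is an edge or a leg, so the arcs at $p$ correspond to the elements of $W_p$. For an arc $x$ at $p$, Section 3 defines $z_x$, $E_x$ and $\lambda_x$. For $a\in A$, put
$$a(x)=a_p(\zeta(z_x)).$$
By (F2), none of these four quantities depends on the choice of endpoint $p$.

Put $\varphi(p)=\psi_p(\eta)$, and call the values of $\varphi$ *critical*. Adjacent vertices have different values of $\varphi$. A *cut at level $c$* is a set $B$ of vertices with
$$\{\varphi<c\}\subset B\subset\{\varphi\le c\}.$$
Let $X_B$ be the set of arcs with exactly one endpoint in $B$. If $\varphi(p)=c$, the arcs of $X_B$ at $p$ correspond to $W_p^+$ when $p\in B$, and to $W_p^-$ when $p\notin B$.

Let $F_i\subset\mathbb R^{X_B}$ be the image of $A^i$. These subspaces increase with $i$, and $F_iF_j\subset F_{i+j}$. Define
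$$h^B_{s,t}(a,b)=\sum_{x\in X_B}\frac{a(x)b(x)e^{-H_{s,t}(x)}}{E_x},\qquad H_{s,t}(x)=s\,\psi_p(\zeta(z_x))-tz_x ,$$
where $p$ is an endpoint of $x$. Note that $H_{s,t}\in F_1$.

For $a\in A^{d-1}$ we have
$$\sum_{x\in X_B}\frac{a(x)}{E_x}=\sum_{p\in B}\ \sum_{w\in W_p}\operatorname{Res}_{z_w}\frac{a_p(\zeta(z))}{\Pi_{W_p}(z)}=0.\tag{1}$$
Indeed, the two residues belonging to an edge inside $B$ cancel, and an arc of $X_B$ has positive slope at its endpoint in $B$. Each inner sum vanishes because the rational function has degree at most $-2$.

### 4.3. An adapted basis

Fix a cut $B$ at level $c$. Put
$$g_p(z)=\psi_p(\xi)+z(\varphi(p)-c).$$
Define the *height* of an arc $x$ at $p$ to be $g(x)=g_p(z_x)$. Then
$$H_{s,cs+\sigma}(x)=s\,g(x)-\sigma z_x.\tag{2}$$

Partition $X_B$ into *blocks* as follows. For each vertex $p$ with $\varphi(p)=c$, the arcs of $X_B$ at $p$ form one block. Every other arc of $X_B$ is a block by itself. Height is constant on each block.

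**Lemma 4.2.** *There are elements $\Theta_x\in F_{\lambda_x}$, for $x\in X_B$, such that $\Theta_x$ agrees with $\beta_x$ on the block of $x$ and vanishes on every other block of height at most $g(x)$. Those with $\lambda_x\le i$ form a basis of $F_i$.*

*Proof.* Choose an endpoint $p$ of $x$ and a number $y$ as follows.

* (a) If $x$ has an endpoint at level $c$, let $p$ be that endpoint. Choose $y$, not a root of $W_p$, with $\theta_y=\beta_x$.
* (b) Otherwise let $p$ be any endpoint, and put $y=z_x$.

Apply Lemma 4.1 to $p$ and $\zeta(y)$. In case (a), $Z=\{p\}$. In case (b), $Z$ is the set of endpoints of $x$. Put
$$\Theta_x=\gamma\prod_{z_0\in\Lambda,\ z_0>y}(z-z_0).$$
This class has degree $\lambda_x$, and it restricts at $p$ to $\beta_x$.

Let $x'$ lie in another block, with $g(x')\le g(x)=g_p(y)$. If $x'$ is a leg with $z_{x'}>y$, then the displayed product vanishes at $x'$. Otherwise $x'$ has an endpoint $r$ with $g_r(y)\le g(x')$. To see this, note that $g_r$ has slope at most zero for $r\in B$, and at least zero for $r\notin B$.

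By Lemma 4.1, $\Theta_x(x')=0$ provided that $r\notin Z$. In case (a), $r\notin Z$ because $x'$ is not at $p$. In case (b), $r\in Z$ would give
$$g_r(y)\le g_r(z_{x'})\le g(x)=g_r(y).$$
Since $g_r$ is then nonconstant, this would force $z_{x'}=z_x$, contrary to genericity at $r$. This proves the vanishing statement.

The $\Theta_x$ form a basis of $\mathbb R^{X_B}$, by block triangularity. The same construction, with $-\zeta(y)$ and the factors $z_0<y$, gives a second basis $\bar\Theta_x\in F_{d-\lambda_x}$. By (1), $F_i$ is orthogonal under the nondegenerate form $h^B_{0,0}$ to every $\bar\Theta_x$ with $\lambda_x>i$. Therefore $\dim F_i\le\#\{x:\lambda_x\le i\}$. ∎

**Lemma 4.3.** *There are constants $\kappa,\kappa'>0$ such that, for $s\ge0$ and all $\sigma$, the determinant $\tau_i(h^B_{s,cs+\sigma})$ is a positive multiple of*
$$D_i(\sigma)+O\big(e^{-\kappa s+\kappa'|\sigma|}\big).$$
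*Here $D_i$ is a finite linear combination of real exponentials. Up to a nonzero factor of the form $\mathrm{const}\cdot e^{\nu\sigma}$, it equals the product of the local determinants $\tau_i(h_\sigma^{J_p})$ over the vertices $p$ at level $c$, where $J_p=W_p^\pm$ is the block at $p$.*

*Proof.* Use the basis $e^{sg(x)/2}\Theta_x$. By (2), an arc $x''$ contributes to the $(x,x')$ entry of the Gram matrix the term
$$\frac{\Theta_x(x'')\Theta_{x'}(x'')}{E_{x''}}\;e^{\sigma z_{x''}}\exp\Big(-s\Big[g(x'')-\frac{g(x)+g(x')}2\Big]\Big).$$
If all three arcs lie in one block, the bracket is zero. In every other nonzero term, the bracket is strictly positive by Lemma 4.2. So, up to the stated error, the matrix is block diagonal. By Lemma 3.1, its block at $p$ is a Gram matrix of $h_\sigma^{J_p}$ on $G_i^{J_p}$. Each remaining block is a nonzero multiple of an exponential in $\sigma$. ∎

### 4.4. Crossing a critical level

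For a critical value $c$, define three cuts:
$$B_-=\{\varphi<c\},\qquad B_+=\{\varphi\le c\},\qquad B_0=B_-\cup\{p:\varphi(p)=c,\ |W_p^+|\le|W_p^-|\}.$$
Thus $B_0$ uses the smaller of the two sets $W_p^\pm$ at each vertex of level $c$.

**Lemma 4.4.** *For $B=B_\pm$ there is a filtered isomorphism*
$$\mathbb R^{X_B}\cong\mathbb R^{X_{B_0}}\oplus\bigoplus_pC_p,$$
*where $p$ runs over the vertices at which $B$ and $B_0$ differ, and $C_p$ is the space $C$ of Lemma 3.2 for $W_p$. After the rescaling of that lemma,*
$$h^B_{s,cs+\sigma}\longrightarrow h^{B_0}_{s,cs}\oplus\bigoplus_pe^{-s\psi_p(\xi)}q_p\qquad(\sigma\to0^\pm),$$
*locally uniformly in $s$. Each $q_p$ is a fixed polarization of $C_p$.*

*Proof.* Let $p$ be at level $c$. Lemma 4.1 for $\zeta=\eta$ gives a class restricting to $\Pi_{W_p^-}$ at $p$. The same lemma for $\zeta=-\eta$, followed by multiplication by $\prod_{z_0\in\Lambda}(z-z_0)$, gives a class restricting to $\Pi_{W_p^+}$.

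Both classes vanish on every arc of $X_B\cup X_{B_0}$ that is not at $p$. Indeed, each such arc has an endpoint with $\varphi\le c$, each such edge has an endpoint with $\varphi\ge c$, and the second class vanishes on all legs.

The divisions with remainder in the proof of Lemma 3.2 can therefore be performed on a class of $A^i$, at the vertex $p$, without changing its values on the other arcs. This gives the filtered isomorphism. On $\mathbb R^{X_{B_0}}$ it is given by $\iota$ on the blocks that change, and by the identity on the common arcs. The limit follows from (2) and Lemma 3.2. ∎

## 5. Proof of Theorem A

### 5.1. The sweep

**Proposition 5.1.** *Let $s>0$, let $t/s$ be noncritical, and put $B=\{\varphi<t/s\}$. Then $h^B_{s,t}$ is a polarization.*

*Proof.* Below the smallest critical value, $X_B$ is empty and there is nothing to prove. Let $c$ be critical, and assume the proposition for $t/s<c$. Let $c^+$ be the next critical value, or $+\infty$ if there is none. We prove the proposition on the cone
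$$U=\{(s,t):s>0,\ c<t/s<c^+\}.$$
Write $t=cs+\sigma$.

*Step 1: $h^{B_0}_{s,cs}$ is a polarization for every $s>0$.*

Fix a compact interval of positive values of $s$. For small $\sigma<0$, the function $|\tau_i(h^{B_-}_{s,cs+\sigma})|$ is log-concave on this interval, by the inductive hypothesis and Lemma 2.1. The rescaling in Lemma 4.4 does not depend on $s$. Passing to the limit, we find a constant $\nu$ such that $f(s)=e^{\nu s}\tau_i(h^{B_0}_{s,cs})$ satisfies
$$|f(s)|\ge\min\big(|f(s_1)|,|f(s_2)|\big)\qquad\text{for }0<s_1<s<s_2 .$$

The function $f$ is real analytic. It is nonzero for large $s$, by Lemma 4.3 and the case $\sigma=0$ of Lemma 3.3. So its zeros are isolated, and the displayed inequality shows that it has no positive zeros. Thus the limit in Lemma 4.4 is nondegenerate on every step of the filtration. As a limit of polarizations, it is a polarization.

*Step 2: moving off the critical ray.*

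Apply Step 1 and Lemma 4.4 with $B=B_+$. Each point $(s,cs)$ with $s>0$ has a neighbourhood whose intersection with $U$ consists of polarizations. These half-neighbourhoods overlap, so they lie in one component $\Omega$ of the polarization locus in $U$.

By Lemma 2.1, $\Omega$ is convex. Its closure contains the ray $\{(s,cs):s\ge0\}$. So $\Omega$ is stable under translation along this ray. In particular, it contains a half-line $\{\sigma=\sigma_0,\ s\ge s_0\}$ with $\sigma_0>0$.

*Step 3: $\Omega=U$.*

Apply Lemma 4.3 to $B_+$ at level $c$. By Lemma 3.3, $D_i$ has no zero on $[\sigma_0,\infty)$. Since it is a finite combination of real exponentials, it satisfies $|D_i(\sigma)|\ge\delta e^{-\kappa''\sigma}$ there, for some $\delta,\kappa''>0$. So, for small $\epsilon>0$ and large $s_1$, no $\tau_i$ vanishes on
$$\{s\ge s_1,\ \sigma_0\le\sigma\le\epsilon s\}\subset U.$$
This set is connected and meets $\Omega$, so it lies in $\Omega$ by (P).

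Let $I$ be the set of $c'\in(c,c^+)$ such that $(s,c's)\in\Omega$ for all large $s$. We have just shown that $I$ is nonempty. Now let $c'\in(c,c^+)$ be arbitrary, and apply Lemma 4.3 at level $c'$. There is no vertex at that level, so each $D_i$ is a nonzero multiple of an exponential. Hence no $\tau_i$ vanishes when $s$ is large and $t/s$ is close to $c'$. By (P), $I$ is open and closed in $(c,c^+)$, so it is the whole interval.

Thus every ray of $U$ eventually lies in $\Omega$. Since $\Omega$ is open and convex and has the origin in its closure, $\Omega=U$. ∎

### 5.2. A Harnack inequality

Choose a graded subspace $N\subset A$ that maps isomorphically onto $H^*(M)$. Then $A=S\otimes N$. Filter $N$ by the subspaces $N^{\le i}$.

Let $\zeta$ be regular. By Lemma 4.1 and a dimension count, evaluation at $\zeta$ identifies $N$ with $\mathbb R^{M^T}$. Define a form on $N$ by
$$h_\zeta(a,b)=\sum_p\frac{a_p(\zeta)\,b_p(\zeta)\,e^{-\psi_p(\zeta)}}{\varepsilon_p(\zeta)}.$$

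Apply Proposition 5.1 with $\xi=\zeta$, generic $\eta$, $\Lambda=\{0\}$, $s=1$ and $t>\max\varphi$. Then $X_B$ consists of one leg at each vertex, the filtered space is $N$, and the form is $h_\zeta$. So **$h_\zeta$ is a polarization for every regular $\zeta$.**

For nonzero $a\in N^i$, let $a^\zeta$ be the unique element of $a+N^{\le i-1}$ that is $h_\zeta$-orthogonal to $N^{\le i-1}$. Put
$$P_\zeta(a)=(-1)^ih_\zeta(a^\zeta,a^\zeta)>0 .$$

**Proposition 5.2.** *Suppose that $(\zeta_0,\ \zeta_1-\zeta_0,\ \{0,1\})$ is generic and that $t>\max_p\psi_p(\zeta_1-\zeta_0)$. Then*
$$P_{\zeta_0}(a)<e^tP_{\zeta_1}(a)\qquad\text{for all nonzero }a\in N^i.$$

*Proof.* Apply Proposition 5.1 to these data, with $s=1$. Now $X_B$ consists of two legs at each vertex, so $\mathbb R^{X_B}=N\oplus N$.

A polynomial in $z$ of degree at most $j$ can take arbitrary values at $0$ and $1$ if $j\ge1$. If $j=0$, the two values are equal. Therefore
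$$F_i=\{(a_0,a_1)\in N^{\le i}\oplus N^{\le i}:\ a_0-a_1\in N^{\le i-1}\}.$$

The two legs at $p$ have $E_x=-\varepsilon_p(\zeta_0)$ and $E_x=\varepsilon_p(\zeta_1)$. So the polarization is $(-h_{\zeta_0})\oplus e^th_{\zeta_1}$. The nonzero vector $(a^{\zeta_0},a^{\zeta_1})$ lies in $F_i\cap F_{i-1}^\perp$, and the inequality follows. ∎

### 5.3. The nonequivariant limit

Fix $\xi,\eta$ such that $(\xi,\eta,\{0\})$ is generic. Put $\zeta_0=\xi$ and $\zeta_1=\epsilon\eta$. The edge functions at a vertex are then
$$(1-z)\alpha(\xi)+\epsilon z\,\alpha(\eta).$$
For all small $\epsilon>0$ they are nonconstant, and their roots are distinct and different from $0$ and $1$. So Proposition 5.2 applies, with a value of $t$ that does not depend on $\epsilon$:
$$P_{\epsilon\eta}(a)>e^{-t}P_\xi(a)>0.\tag{3}$$

Expanding the exponential and applying (F1), we see that as $\epsilon\to0$ the form $h_{\epsilon\eta}$ converges to
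$$h_0(a,b)=\int_Mab\,e^L\qquad\text{on }N\cong H^*(M).$$

Suppose inductively that $h_0$ is a polarization on $N^{\le i-1}$. For nonzero $a\in N^i$, the vectors $a^{\epsilon\eta}$ then converge to the element $a^0\in a+N^{\le i-1}$ that is $h_0$-orthogonal to $N^{\le i-1}$. By (3),
$$(-1)^ih_0(a^0,a^0)\ge e^{-t}P_\xi(a)>0 .$$
So $h_0$ is a polarization on $N^{\le i}$, and by induction on all of $N$. Lemma 2.2 completes the proof of Theorem A. ∎

## 6. Proof of Corollary B

Part 1 is immediate from HL.

**Part 2.** We may assume that $T=(S^1)^r$ acts effectively. Let $\mu=(\mu_1,\dots,\mu_r)$ be the moment map, $\Delta$ its image, and $f$ the Duistermaat–Heckman density. Choose $\rho>\operatorname{diam}\Delta$.

Let $(S^1)^{2r}$ act on $M\times(\mathbb C^{m+1})^{2r}$ as follows. The factor $(j,\pm)$ acts on $M$ through the $j$-th circle with exponent $\pm1$, and it acts by scalars on its own copy of $\mathbb C^{m+1}$. For $y\in\Delta$, reduce at the level
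$$\pm\mu_j+\tfrac12|u_{j,\pm}|^2=\rho\pm y_j\qquad(1\le j\le r).$$
All the vectors $u_{j,\pm}$ are nonzero on this level set, so the action there is free. The quotient $M_m(y)$ is an $M$-bundle over $(\mathbb{CP}^m)^{2r}$.

This quotient is a Hamiltonian GKM manifold for $T\times(S^1)^{2r(m+1)}$. Indeed, its vertical weights restrict on $T$ to the weights of $M$. Its horizontal weights are those of $(\mathbb{CP}^m)^{2r}$, and they vanish on $T$.

By [DH], the symplectic class of $M_m(y)$ is affine in $y$. Its volume is a constant multiple of
$$V_m(y)=\int_\Delta f(x)\prod_{j=1}^r\big(\rho^2-(x_j-y_j)^2\big)^m\,dx .$$
HR for $i=0,1$ implies that the logarithm of the volume polynomial has negative semidefinite Hessian at the symplectic class. So Theorem A shows that $V_m$ is log-concave on $\Delta$.

After normalization, the kernels $\prod_j(\rho^2-x_j^2)^m$ on $[-\rho,\rho]^r$ form an approximate identity. The normalized functions $V_m$ therefore converge to the piecewise polynomial function $f$ almost everywhere on $\Delta$. A lower limit of concave functions is concave, so $f$ agrees almost everywhere with a log-concave function.

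**Part 3.** The canonical classes $\alpha_p$ give a basis of $H^*(M)$. In this basis, $[\omega]\alpha_p$ is a linear combination of the $\alpha_q$ for which $p\to q$ is an edge of the canonical graph [ST, §3].

The invertible matrix of $[\omega]^{n-2i}$ is a product of $n-2i$ such one-step matrices. By the Cauchy–Binet formula, there is a composable sequence of nonzero $b_{2i}\times b_{2i}$ minors, one from each factor. Choosing a nonzero term in each minor gives the disjoint paths. ∎

## 7. Proof of Theorem C

Set the equivariant parameter equal to $1$. This identifies $H^{2i}_{S^1}(M)$ with a space $F_i$ of functions on the fixed set, and $F_i/F_{i-1}=H^{2i}(M)$. Write $\bar a$ for the image of $a\in F_i$ in this quotient.

Choose conventions so that $-\mu\in F_1$ lifts $[\omega]$. Let $2\lambda(p)$ be the index of $\mu$ at $p$. Then $\varepsilon_p$ has sign $(-1)^{\lambda(p)}$. The sum $\sum_pa(p)/\varepsilon_p$ vanishes for $a\in F_{n-1}$, and it equals $\int_M\bar a$ for $a\in F_n$.

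By [Ki], each fixed point $p$ has a *flow-up class* in $F_{\lambda(p)}$. It is nonzero at $p$ and zero at all $q\neq p$ with $\mu(q)\le\mu(p)$. Reversing $\mu$ gives a *flow-down class* in $F_{n-\lambda(p)}$.

### 7.1. Dimension six

Let $a\in F_1$ be nonconstant, with $\int_M\bar a\,\omega^2=0$. We must show that $\int_M\bar a^2\omega<0$. The argument combines the fact that the reduced spaces have $b^+=1$, as in [Li], with a Brunn–Minkowski type integration.

For noncritical $t\in(\min\mu,\max\mu)$, put
$$I_t(b,b')=\sum_{\mu(p)<t}\frac{b(p)b'(p)}{\varepsilon_p},\qquad \omega_t=t-\mu,\qquad v(t)=I_t(\omega_t,\omega_t).$$
By [DH], $v$ is a positive multiple of the Duistermaat–Heckman density. It extends to a $C^1$ function that is positive on $(\min\mu,\max\mu)$.

Let $n_j$ be the number of fixed points below $t$ with $\lambda=j$. On functions on the fixed points below $t$, the form $I_t$ has signature $(1+n_2,n_1)$. The flow-down classes of the points below $t$ with $\lambda=2$ span an $n_2$-dimensional space $R\subset F_1$, supported below $t$. By localization, $I_t(R,F_1)=0$. So $F_1$ maps into $R^\perp/R$, which is nondegenerate with exactly one positive square. Therefore, for $b\in F_1$,
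$$I_t(b,\omega_t)=0\ \Longrightarrow\ I_t(b,b)\le0,\ \text{ with equality only if }I_t(b,F_1)=0.\tag{4}$$

Put $g(t)=I_t(a,\omega_t)$ and
$$\chi(t)=\frac1{v(t)}\sum_{\mu(p)<t}\frac{a(p)(t-\mu(p))^2}{\varepsilon_p}.$$
The function $\chi$ is $C^1$. It is constant near both ends of the interval; at the upper end this uses $\int_M\bar a\,\omega^2=0$. Also $(v\chi)'=2g$, so
$$I_t(a-\chi,\omega_t)=g-\tfrac12\chi v'=\tfrac12v\chi'.$$
Thus $b_t=a-\chi-\tfrac12\chi'\omega_t$ is $I_t$-orthogonal to $\omega_t$, and
$$I_t(b_t,b_t)=I_t(a,a)-2\chi g'+\tfrac12\chi^2v''-\tfrac14v\chi'^2 .$$

Integrate over the moment interval. The functions $g$ and $v'$ are continuous and vanish at both ends, and $\int I_t(a,a)\,dt=\int_M\bar a^2\omega$. Integration by parts gives
$$\int_M\bar a^2\omega=\int I_t(b_t,b_t)\,dt-\frac34\int v\chi'^2\,dt\ \le\ 0 .$$

Suppose equality holds. Then $\chi$ is constant, and (4) gives $I_t(a-\chi,F_1)=0$ for all noncritical $t$ in the interval. The same is true outside the interval, by localization. Taking the jump at a critical value $c$, we obtain
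$$\sum_{\mu(p)=c}\frac{(a(p)-\chi)\,b(p)}{\varepsilon_p}=0\qquad\text{for all }b\in F_1.$$
For each $p$, either its flow-up class or its flow-down class lies in $F_1$. Taking $b$ to be that class gives $a(p)=\chi$. So $a$ is constant, a contradiction. ∎

### 7.2. Index-increasing moment maps

Choose numbers $c_0<\dots<c_{n-1}$ such that $c_j$ strictly separates the values of $\mu$ at points with $\lambda=j$ from those at points with $\lambda=j+1$. We prove HR in degree $2k$ by induction on $k\le n/2$. HL then follows as in Lemma 2.2.

Put $f=\prod_{j=k}^{n-1-k}(c_j-\mu)$. The sign of $f(p)/\varepsilon_p$ is $(-1)^{\min(k,\,\lambda(p),\,n-\lambda(p))}$. Consider the nondegenerate form
$$q(a,b)=(-1)^k\sum_p\frac{f(p)a(p)b(p)}{\varepsilon_p}$$
on all functions on the fixed set. It has exactly $2(b_{2k-2}+b_{2k-6}+\cdots)$ negative squares.

On $F_k$, the form $q$ is the pullback of $\bar q(a,b)=(-1)^k\int_Mab\,\omega^{n-2k}$ from $F_k/F_{k-1}=H^{2k}(M)$. Subtracting $\dim F_{k-1}$, we see that any subspace of $H^{2k}(M)$ on which $\bar q\le0$ has dimension at most
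$$\nu=b_{2k-2}-b_{2k-4}+b_{2k-6}-\cdots .$$

Let $\mathrm{Prim}^{2j}$ be the kernel of $\omega^{n-2j+1}$ on $H^{2j}(M)$. By induction, the subspace
$$\bigoplus_{j=k-1,\,k-3,\dots}\omega^{k-j}\,\mathrm{Prim}^{2j}$$
has dimension $\nu$, and $\bar q$ is negative definite on it. It is also $\bar q$-orthogonal to $\mathrm{Prim}^{2k}$. A nonzero class $a\in\mathrm{Prim}^{2k}$ with $\bar q(a,a)\le0$ would therefore give a subspace of dimension $\nu+1$ on which $\bar q\le0$. This is impossible, so HR holds in degree $2k$. ∎
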